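\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\sA}{\mathcal A}
\newcommand{\sG}{\mathcal G}
\newcommand{\sK}{\mathcal K}
\newcommand{\sN}{\mathcal N}
\newcommand{\sQ}{\mathcal Q}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\nn}{\mathsf n}
\newcommand{\an}{\mathsf a}
\newcommand{\ep}{\varepsilon}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sym}{sym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title[Real quadratic invariants beyond square-root cancellation]{Modular invariants for real quadratic fields beyond square-root cancellation}
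\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The trace of the cycle integrals of the $j$-function of discriminant $D$ has an asymptotic formula whose error is expected to be $O(D^{1/4+\ep})$. We prove unconditionally that for almost all $D$ the error is $o(D^{1/4})$: its absolute value is $O(D^{1/4}(\log\log D)^{-1/4})$ on average, although its root mean square is $\gg D^{1/4}$. The same holds for twists by genus characters, for surface integrals, and for sums of Kloosterman sums of half-integral weight. The proof uses a mean value theorem in residue classes for the Fourier coefficients of arbitrary automorphic functions of half-integral weight. In it the continuous spectrum gives rise to a critical multiplicative chaos.
\end{abstract}

\maketitle

\section{Introduction}

An ideal class of an imaginary quadratic field determines a point of the modular surface, and the value of the $j$-function there is a singular modulus. An ideal class of a real quadratic field determines a closed geodesic, and the corresponding invariant is the integral of $j$ along it. The sum of these integrals over the class group has a well-known asymptotic formula. This paper concerns the size of the error in that formula for a typical discriminant.

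Let $D>0$ be a nonsquare discriminant and let $\sQ_D$ be the set of integral binary quadratic forms of discriminant $D$. Put $\Gamma_1=\mathrm{PSL}_2(\Z)$, and let $\mathcal C_Q$ be the closed geodesic attached to $Q\in\Gamma_1\backslash\sQ_D$. If $D=dd'$ is a factorization into discriminants with $d$ fundamental (we allow $d=1$), write $\chi_d$ for the associated genus character. For $m\geq1$ let $j_m=e(-mz)+O(e(z))$ be the usual polynomial in $j$, so that $j_1=j-744$. The regularized mean value of $j_m$ is $-24\sigma_1(m)$. For $d>0$ we therefore set
\begin{equation}\label{eq:E-cycle}
E_m(d,d'):=\sum_{Q\in\Gamma_1\backslash\sQ_D}\chi_d(Q)\int_{\mathcal C_Q}\bigl(j_m(z)+24\sigma_1(m)\bigr)\frac{|dz|}{y}.
\end{equation}

The geodesics have total length $D^{1/2+o(1)}$. Duke, Imamo\=glu, and T\'oth \cite{DIT-cycle} conjectured that $E_1(1,D)$ is of smaller order, and this was proved with a power saving by Duke, Friedlander, and Iwaniec \cite{DFI} and by Masri \cite{Masri}. Using Young's subconvexity bounds \cite{Young}, Andersen and Duke \cite{AD} obtained
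\[
E_m(d,d')\ll m^{\frac89}D^{\frac{13}{27}}(mD)^\ep .
\]
Square-root cancellation would mean an error of size $D^{1/4}$. Up to a factor $D^\ep$ this is what the Lindel\"of hypothesis suggests, and it is the scale on which Luo, Rudnick, and Sarnak \cite{LRS} computed the variance of the analogous traces of cusp forms. Our first result shows that the typical error is smaller.

\begin{theorem}\label{thm:cycle}
Fix $m\geq1$ and a positive fundamental discriminant $d$. For large $X$ we have
\begin{equation}\label{eq:main}
\frac1X\sum_{|d'|\leq X}\frac{|E_m(d,d')|}{(dd')^{1/4}}\ll\frac1{(\log\log X)^{1/4}},
\end{equation}
where $d'$ runs over the discriminants for which $dd'$ is positive and not a square.
\end{theorem}

In particular, let $\psi(D)$ tend to infinity arbitrarily slowly. Then for a set of fundamental discriminants $D>0$ of relative density one,
\[
\sum_{Q\in\Gamma_1\backslash\sQ_D}\int_{\mathcal C_Q}j(z)\frac{|dz|}y=720\sum_{Q\in\Gamma_1\backslash\sQ_D}\operatorname{length}(\mathcal C_Q)+O\biggl(\frac{\psi(D)\,D^{1/4}}{(\log\log D)^{1/4}}\biggr).
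\]

For negative $d$ and $d'$ the sum \eqref{eq:E-cycle} vanishes, and its place is taken by integrals over the hyperbolic surfaces of \cite{DIT-geom}. We regularize these as in \cite[\S2]{AD}. Let $\nu_Q(z)$ be the signed number of crossings of $\mathcal C_Q$ by a path from $i\infty$ to $z$ in the standard fundamental domain $\mathcal F$, and put
\[
E_m(d,d'):=\frac1{4\pi}\sum_{Q\in\Gamma_1\backslash\sQ_D}\chi_d(Q)\int_{\mathcal F}\bigl(j_m(z)+24\sigma_1(m)\bigr)\nu_Q(z)\frac{dx\,dy}{y^2}\qquad(d<0).
\]
This is the error term in \cite[Theorem~1.2]{AD}.

\begin{theorem}\label{thm:surface}
The bound \eqref{eq:main} also holds for each fixed $m\geq 1$ and each fixed negative fundamental discriminant $d$.
\end{theorem}

Neither theorem has an analogue in mean square, and the normalized error is occasionally very large.

\begin{theorem}\label{thm:large}
Fix a fundamental discriminant $d$ of either sign. There is a constant $c>0$ such that, for large $X$ and with $d'$ as in \eqref{eq:main},
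\[
\frac1X\sum_{|d'|\leq X}\frac{|E_1(d,d')|^2}{(dd')^{1/2}}\gg1\qquad\text{and}\qquad\max_{|d'|\leq X}\frac{|E_1(d,d')|}{(dd')^{1/4}}\geq\exp\biggl(\frac{c\sqrt{\log X}}{\log\log X}\biggr).
\]
\end{theorem}

All three theorems come from a statement about Kloosterman sums. Let $k=\pm\frac12=\lambda+\frac12$, and call an integer $n$ \emph{admissible} if $(-1)^\lambda n\equiv0,1\pmod4$. For admissible $m,n$ and $4\mid c$, the Kloosterman sum of the Kohnen plus space is
\[
S_k^+(m,n,c):=\iota_c\,e(-\tfrac k4)\sum_{\substack{d\bmod c\\(d,c)=1}}\leg cd\ep_d^{2k}\,e\Bigl(\frac{m\bar d+nd}c\Bigr).
\]
Here $\iota_c=1$ if $8\mid c$ and $\iota_c=2$ otherwise, while $\ep_d=1$ for $d\equiv1\pmod 4$ and $\ep_d=i$ for $d\equiv 3\pmod4$. Let $\varphi$ be a smooth real function on $(0,\infty)$ such that, for every $i\geq0$,
\begin{equation}\label{eq:phi}
\varphi^{(i)}(x)\ll_i x^{\frac13-i}\quad(x\leq1),\qquad\varphi^{(i)}(x)\ll_i x^{-\frac13}\quad(x\geq1).
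\end{equation}
Fix an admissible $m\geq1$, and let $\sN$ be the set of admissible $n\geq1$ for which $mn$ is not a square. For $n\in\sN$ the series
\[
\sK_\varphi(m,n):=\sum_{4\mid c>0}\frac{S_k^+(m,n,c)}c\,\varphi\Bigl(\frac{4\pi\sqrt{mn}}c\Bigr)
\]
converges, by partial summation and \cite[Theorem~1.3]{AD}. The uniform Linnik--Selberg conjecture predicts that it is $O(n^\ep)$ for compactly supported $\varphi$. We show that it tends to zero along a set of density one in $\sN$.

\begin{theorem}\label{thm:kloo}
With this notation, the following hold for large $X$.
\begin{enumerate}
\item[(i)] We have
\[
\frac1X\sum_{n\in\sN,\ n\leq X}|\sK_\varphi(m,n)|\ll\frac1{(\log\log X)^{1/4}}.
\]
\item[(ii)] Suppose that $\int_0^\infty\varphi(x)J_{\kappa-1}(x)\frac{dx}x\neq0$ for infinitely many $\kappa>2$ with $\kappa\equiv k\pmod2$. Then, for some $c>0$,
\[
\frac1X\sum_{n\in\sN,\ n\leq X}|\sK_\varphi(m,n)|^2\gg1,\qquad\max_{n\in\sN,\ n\leq X}|\sK_\varphi(m,n)|\geq\exp\biggl(\frac{c\sqrt{\log X}}{\log\log X}\biggr).
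\]
\end{enumerate}
\end{theorem}

The Kuznetsov formula of \cite{AD} expands $\sK_\varphi(m,n)$ into the $n$-th coefficients of infinitely many cusp forms and an integral of quadratic Dirichlet $L$-functions. The coefficients of a single cusp form are square roots of central $L$-values, and Radziwi\l\l{} and Soundararajan \cite{RS} showed in the case of elliptic curves that such values are usually small. The integral is essentially a smoothed quadratic character sum whose length is the square root of the conductor. It is responsible for the rate in (i).

The closest earlier work is due to Harper, who discovered the saving $(\log\log X)^{-1/4}$ for random multiplicative functions \cite{Harper1} and then for sums of Dirichlet characters to a given prime modulus \cite{Harper2}. From these papers we take the strategy of conditioning on the small primes, imposing a barrier, and applying a ballot theorem, as well as the use of polynomial approximation to pass to a random model. In (ii) we prescribe a quadratic character at the small primes, as Hoffstein and Lockhart \cite{HL2} did for $L$-values; see also \cite{GKS}.

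We do not treat the spectral terms one at a time. Instead we realize $\sK_\varphi(m,n)$, up to a small error, as the $n$-th Fourier coefficient of one function on the metaplectic group. The main tool is Theorem~\ref{thm:mean}, which applies to any such function. It says that if $n$ is weighted by the square of the $n$-th coefficient, then $n$ is distributed in residue classes as a mixture of product measures with densities
\[
\prod_p\biggl(1+\frac{\sqrt p}{p+1}\,\lambda_\pi(p)\leg{(-1)^\lambda n}p\biggr).
\]
Here $\lambda_\pi(p)$ is a Hecke eigenvalue, and the mixture is taken with respect to the spectral measure of the function. The proof needs only Shimura's Hecke operators and the equidistribution of closed horocycles.

\begin{remark}
Our results leave open the problem of improving the bounds that hold for every $D$. We also do not prove that the exponent $\frac14$ of $\log\log X$ in \eqref{eq:main} is sharp, although the analogy with \cite{Harper1} suggests that it is.
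\end{remark}

Section~\ref{sec:reduction} deduces the first three theorems from Theorem~\ref{thm:kloo}. Section~\ref{sec:background} collects background, and Section~\ref{sec:mean} contains the mean value theorem. We construct the required Poincar\'e series in Section~\ref{sec:poincare} and study the random model in Section~\ref{sec:random}. Theorem~\ref{thm:kloo} is proved in Section~\ref{sec:proof}. Implied constants may depend on $m$, $d$, and $\varphi$. The letter $C$ denotes a large constant that may change from line to line.

\section{From geometric invariants to Kloosterman sums}\label{sec:reduction}

Let $T_m(d',d;c)$ be the quadratic Weyl sum of \cite[\S2]{AD}. The formulas proved there express $E_m(d,d')$ as a nonzero constant multiple of
\[
\sum_{4\mid c>0}T_m(d',d;c)\,f\Bigl(\frac{4\pi m\sqrt D}c\Bigr),
\]
where
\[
f(x)=\begin{cases}\sin x&\text{if }d>0,\\ \operatorname{Ci}(2x)\sin x-\operatorname{Si}(2x)\cos x+(\log2)\sin x&\text{if }d<0.\end{cases}
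\]
Kohnen's identity, also recorded there, reads
\[
T_m(d',d;c)=\sum_{u\mid(m,c/4)}\leg du\sqrt{\frac{2u}c}\,S^+_{1/2}\Bigl(d',\frac{m^2d}{u^2},\frac cu\Bigr).
\]
The Kloosterman sums are symmetric in their first two arguments, and $S_k^+(m,n,c)=S_{-k}^+(-m,-n,c)$. Take $k=\frac12\operatorname{sgn}d$ and $\varphi(x)=f(x)/\sqrt x$, which satisfies \eqref{eq:phi}. Then
\begin{equation}\label{eq:reduction}
\frac{E_m(d,d')}{D^{1/4}}=c_k\sqrt m\sum_{u\mid m}\leg du\frac1{\sqrt u}\,\sK_\varphi\Bigl(\frac{m^2|d|}{u^2},|d'|\Bigr)
\end{equation}
with a constant $c_k\neq0$. Thus Theorem~\ref{thm:kloo}(i) implies Theorems~\ref{thm:cycle} and~\ref{thm:surface}.

For Theorem~\ref{thm:large} we check the hypothesis of Theorem~\ref{thm:kloo}(ii), using the formula \cite[\S13.41]{Watson}
\[
\int_0^\infty J_{\kappa-1}(x)J_\nu(x)\frac{dx}x=\frac2\pi\,\frac{\sin\frac\pi2(\kappa-1-\nu)}{(\kappa-1)^2-\nu^2}.
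\]
If $d>0$, then $\varphi=\sqrt{\pi/2}\,J_{1/2}$ and $\kappa-\frac32$ is odd, so the integral at $\nu=\frac12$ is nonzero. If $d<0$, then $\varphi=\sqrt{\pi/2}\,(\partial_\nu+\log2)J_\nu|_{\nu=1/2}$ and $\kappa-\frac32$ is even, so the right-hand side has a simple zero at $\nu=\frac12$. In both cases the hypothesis holds for every $\kappa>2$ with $\kappa\equiv k\pmod 2$.

\section{Background}\label{sec:background}

We use Shimura's group \cite{Shimura}. Let $\sG$ consist of the pairs $(g,\epsilon)$, where $g=\mat abcd\in\SL_2(\R)$ and $\epsilon(z)=t\sqrt{cz+d}$ with $|t|=1$. The product is $(g,\epsilon)(g',\epsilon')=(gg',\epsilon(g'z)\epsilon'(z))$. Put
\[
\nn(x)=\bigl(\mat1x01,1\bigr),\qquad\an(y)=\Bigl(\mat{y^{1/2}}00{y^{-1/2}},y^{-1/4}\Bigr).
\]
We embed $\Gamma=\Gamma_0(4)$ in $\sG$ by taking $\epsilon(z)=\theta(\gamma z)/\theta(z)$, where $\theta(z)=\sum_{n\in\Z} e(n^2z)$. For $c>0$ this equals $\leg cd\ep_d^{-1}\sqrt{cz+d}$.

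Let $\sA$ be the space of smooth functions $F$ on $\Gamma\backslash\sG$ that satisfy $F(g,t\epsilon)=t^{-2k}F(g,\epsilon)$ and are bounded together with all their derivatives along left-invariant vector fields. The components of $F$ under right rotations are the classical automorphic functions of weights $\kappa\equiv k\pmod2$. We write $\|F\|$ for the sum of the sup-norms of the derivatives of $F$ up to a large fixed order. Inner products are taken with respect to invariant probability measures. The Fourier coefficients of $F$ are
\[
a_F(n,y):=\int_0^1F(\nn(x)\an(y))e(-nx)\,dx.
\]

For odd squarefree $\ell$ write $\chi_n(\ell)=\leg{(-1)^\lambda n}\ell$. The double coset $\Gamma\an(\ell^2)\Gamma$ is the union of $\prod_{p\mid\ell}p(p+1)$ cosets $\Gamma\xi$, and we put
\[
T_\ell F(g):=\frac1\ell\sum_\xi F(\xi g).
\]
These operators are self-adjoint, they commute with each other and with right translations, and $T_\ell=\prod_{p\mid\ell}T_p$. We need the part of the coset decomposition that produces the quadratic symbol in Shimura's formula \cite[Theorem~1.7 and its proof]{Shimura}. For each reduced residue $h$ modulo $\ell$ there is a representative $\xi_h$ such that
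\begin{equation}\label{eq:cosets}
F(\xi_hg)=\eta_hF(\nn(h/\ell)g),\qquad|\eta_h|=1,\qquad\sum_h\eta_h\,e(nh/\ell)=\sqrt\ell\,\chi_n(\ell).
\end{equation}

Let $\sA^+$ be the plus space, that is, the subspace fixed by Kohnen's self-adjoint operator $L$ (see \cite[\S5]{AD}). This operator is a combination of left translations, and $L+\frac12$ maps $\sA$ into $\sA^+$. We write $\pi$ for a point of the joint spectrum of the $T_p$ and the Casimir operator on the $L^2$-closure of $\sA^+$. Let $\lambda_\pi(p)$ be the eigenvalue of $T_p$, and let $\Lambda_\pi$ be $2$ plus the absolute value of the Casimir eigenvalue. The raising and lowering operators reduce the description of the spectrum to Maass forms of weight $k$, holomorphic forms, and their conjugates. By the Shimura correspondence \cite{Kohnen80,KS,BM}, as summarized in \cite[\S\S3, 5, 6]{AD}, there are three cases.
\begin{enumerate}
\item[(a)] The \emph{residual} point comes from $\theta$, and $\lambda_\pi(p)=p^{1/2}+p^{-1/2}$.
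\item[(b)] At a \emph{cuspidal} point, the $\lambda_\pi(p)$ are the normalized Hecke eigenvalues of a holomorphic or Maass cusp form $f$ for $\Gamma_1$, of analytic conductor $O(\Lambda_\pi^C)$. There are $O(T^C)$ such points with $\Lambda_\pi\leq T$.
\item[(c)] At a \emph{continuous} point, $\lambda_\pi(p)=2\cos(t\log p)$ with $t\in\R$, and $\Lambda_\pi\asymp1+t^2$.
\end{enumerate}
For $F,H\in\sA^+$ let $\mu_{F,H}$ be the spectral measure, so that
\[
\langle T_\ell F,H\rangle=\int\prod_{p\mid\ell}\lambda_\pi(p)\,d\mu_{F,H}(\pi).
\]
From now on $p$ denotes an odd prime. We put
\[
b_p(\pi):=\frac{\sqrt p}{p+1}\lambda_\pi(p),\qquad v(\pi,P):=\sum_{p\leq P}b_p(\pi)^2 .
\]
At the residual point $b_p=1$. At all other points $|b_p|\leq\frac9{10}$, because $|\lambda_\pi(p)|\leq p^{7/64}+p^{-7/64}$ by \cite{KimSarnak}.

\begin{lemma}\label{lem:v}
Let $P=\exp(e^N)$ with $N\geq 1$. If $\pi$ is not residual, then $v(\pi,P)\ll e^N+\log\Lambda_\pi$. If $\pi$ is cuspidal and $\Lambda_\pi\leq N^A$, then $v(\pi,P)\geq N/2$ once $N$ is large in terms of $A$.
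\end{lemma}

\begin{proof}
The continuous case is trivial. In the cuspidal case let $\mathcal D(s)=\zeta(s)L(s,\sym^2f)$ and $\sigma=1+e^{-N}$. The Dirichlet series $-\mathcal D'/\mathcal D$ has nonnegative coefficients, and the Hadamard factorization gives
\[
\sum_p\frac{\lambda_\pi(p)^2\log p}{p^\sigma}\leq-\frac{\mathcal D'}{\mathcal D}(\sigma)\ll e^N+\log\Lambda_\pi
\]
(see \cite[\S\S5.3--5.4]{IK}). This proves the first claim. When $\Lambda_\pi\leq N^A$, it also shows that the primes $p>P$ contribute $O(1)$ to $\log\mathcal D(\sigma)$. The higher prime powers contribute $O(1)$ by \cite{KimSarnak}. Hence $v(\pi,P)\geq\log\mathcal D(\sigma)-O(1)$.

Hoffstein and Lockhart \cite{HL1} proved that $L(1,\sym^2f)\gg\Lambda_\pi^{-1}$, and the convexity bound gives $L(\sigma,\sym^2f)=L(1,\sym^2f)+O(\Lambda_\pi^Ce^{-N})$. Therefore $\log\mathcal D(\sigma)\geq N-O_A(\log N)$.
\end{proof}

Finally, we need the equidistribution of closed horocycles \cite{Sarnak}, with polynomial dependence on the level.

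\begin{lemma}\label{lem:horocycle}
There is an absolute constant $\delta>0$ with the following property. If $U$ is a smooth function on $\Gamma_1(q)\backslash\SL_2(\R)$ and $0<y\leq 1$, then
\[
\int_0^1U(\nn(x)\an(y))\,dx=\langle U,1\rangle+O\bigl(q^Cy^\delta\|U\|\bigr).
\]
\end{lemma}

\begin{proof}
This is the usual thickening argument. Smooth the measure $dx$ on $\{\nn(x)\}$ at scale $\rho$ in the diagonal and lower unipotent directions. The result is a probability density with Sobolev norms $O((q/\rho)^C)$. Right translation by $\an(y)$ does not expand these two directions, so the smoothing changes the integral by $O(\rho\|U\|)$. By Selberg's spectral gap \cite{Selberg}, matrix coefficients of smooth functions of mean zero decay like $y^{1/5}$ along $\an(y)$, uniformly in $q$. The total error is thus $O((\rho+(q/\rho)^Cy^{1/5})\|U\|)$, and we take $\rho$ to be a small power of $y$.
\end{proof}

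\section{A mean value theorem in residue classes}\label{sec:mean}

Let $\Pb$ be the uniform probability measure on $\prod_p\Z/p\Z$. Let $\Pb_\pi$ be the product measure whose $p$-th factor has density $1+b_p(\pi)\chi_n(p)$ with respect to the uniform measure. We write $\E$ and $\E_\pi$ for the corresponding expectations.

\begin{theorem}\label{thm:mean}
Let $F,H\in\sA^+$, let $\ell$ be odd and squarefree, and let $\Phi$ be a function on $\Z/\ell\Z$. For $0<y\leq1$ we have
\[
\sum_{n\in\Z}\Phi(n)\,a_F(n,y)\overline{a_H(n,y)}=\int\E_\pi[\Phi]\,d\mu_{F,H}(\pi)+O\bigl(\ell^Cy^\delta\|\Phi\|_\infty\|F\|\,\|H\|\bigr).
\]
\end{theorem}

\begin{proof}
Expand $\Phi$ in additive characters and replace $\ell$ by a divisor where necessary. It then suffices to take $\Phi(n)=e(nh/\ell)$ with $(h,\ell)=1$. By Parseval's identity and \eqref{eq:cosets}, the sum equals
\[
\overline{\eta_h}\int_0^1U(\nn(x)\an(y))\,dx,\qquad U(g):=F(\xi_hg)\overline{H(g)}.
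\]
The function $U$ descends to $\Gamma_1(4\ell^2)\backslash\SL_2(\R)$, and $\|U\|\ll\|F\|\,\|H\|$. By Lemma~\ref{lem:horocycle} we may replace the integral by the mean value of $U$.

Since $F$ and $H$ are $\Gamma$-invariant, the mean value of $F(\xi g)\overline{H(g)}$ is the same for every $\xi$ in the double coset. Averaging over the cosets, we find that the main term is
\[
\overline{\eta_h}\,\frac{\ell\,\langle T_\ell F,H\rangle}{\prod_{p\mid\ell}p(p+1)}=\frac{\overline{\eta_h}}{\sqrt\ell}\int\prod_{p\mid\ell}b_p(\pi)\,d\mu_{F,H}(\pi).
\]
On the other hand, $e(nh/\ell)$ is orthogonal to every function whose period is a proper divisor of $\ell$. Hence
\[
\E_\pi[e(nh/\ell)]=\E\bigl[e(nh/\ell)\chi_n(\ell)\bigr]\prod_{p\mid\ell}b_p(\pi)=\frac{\overline{\eta_h}}{\sqrt\ell}\prod_{p\mid\ell}b_p(\pi),
\]
by Fourier inversion in \eqref{eq:cosets}.
\end{proof}

\section{Poincar\'e series in the plus space}\label{sec:poincare}

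We abbreviate $\sK_\varphi(n)=\sK_\varphi(m,n)$. Fix a smooth function $V\geq0$ that is supported in $[\frac12,3]$ and equals $1$ on $[1,2]$. Fix also an odd prime $p_0\nmid m$. Every admissible $n\geq1$ with
\begin{equation}\label{eq:p0}
\chi_n(p_0)=-\chi_m(p_0)
\end{equation}
lies in $\sN$. Using a smooth dyadic partition of unity, write $\varphi=\sum_{j\in\Z}\omega_j$ with $\omega_j$ supported in $[2^{j-1},2^{j+1}]$. For $Y\geq1$ put $\varphi_Y=\sum_{2^{|j|}\leq Y}\omega_j$. We begin with a crude mean square bound.

\begin{lemma}\label{lem:crude}
For $X\geq2$ and $j\in\Z$ we have
\begin{equation}\label{eq:crude}
\frac1X\sum_{\substack{n\in\sN\\X/2\leq n\leq3X}}|\sK_{\omega_j}(n)|^2\ll2^{-2|j|/3}(|j|+\log X)^C .
\end{equation}
Consequently, over the same range of $n$,
\begin{equation}\label{eq:tail}
\frac1X\sum_n|\sK_\varphi(n)|^2\ll(\log X)^C,\qquad\frac1X\sum_n|\sK_\varphi(n)-\sK_{\varphi_Y}(n)|^2\ll\frac{(\log X)^C}{Y^{1/2}} .
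\end{equation}
\end{lemma}

\begin{proof}
Suppose that $j\leq0$. We apply the Kuznetsov formula \cite[Theorem~5.3]{AD} and use its notation. The theta function does not contribute because $mn$ is not a square, and all other spectral parameters are real. Inserting the power series of the Bessel functions and integrating by parts gives
\[
\widehat\omega_j(r)\ll_A2^{-|j|/3}(1+|j|)(1+|r|)^{-A},\qquad\widetilde\omega_j(\kappa)\ll_A2^{-|j|/3}\kappa^{-A}.
\]
For $L^2$-normalized Maass and holomorphic cusp forms, Parseval's identity on a horocycle gives the Hecke bounds
\[
\sum_{n\leq X}\frac{n|\rho(n)|^2}{\cosh\pi r}\ll X(1+|r|)^C,\qquad\sum_{n\leq X}\Gamma(\kappa)|\rho_g(n)|^2\ll X\kappa^C.
\]
These also bound the $m$-th coefficients. In the Eisenstein term write $(-1)^\lambda n=w^2d$ with $d$ fundamental. The dependence on $n$ is through a factor of size at most $\sigma_0(w)^2|L(\frac12+2ir,\chi_d)|$, and Jutila \cite{Jutila} proved that
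\[
\sum_{|d|\leq X}\int_{-T}^T|L(\tfrac12+it,\chi_d)|^2\,dt\ll XT(\log XT)^C\qquad(X,T\geq2).
\]
Minkowski's inequality over the spectrum now gives \eqref{eq:crude}.

Suppose that $j>0$. Only moduli $c\asymp2^{-j}\sqrt X$ occur, so we may assume that $2^j\ll\sqrt X$. Let $\sK(n;\xi)$ be the sum $\sK_{\omega_j}(n)$ with $n$ replaced by a real variable $\xi$ in the argument of $\omega_j$. Split the range of $n$ into intervals $I$ of length $\asymp 2^{-j}X$, and open the Kloosterman sums. Since $c^2\ll|I|$, the classical large sieve gives
\[
\sum_{n\in I}\Bigl(|\sK(n;\xi)|^2+|I|^2|\partial_\xi\sK(n;\xi)|^2\Bigr)\ll2^{-2j/3}|I|\qquad(\xi\in I).
\]
By Sobolev's inequality, $|\sK(n;n)|^2$ is at most a constant times the average of the $n$-th summand over $\xi\in I$. This proves \eqref{eq:crude}. Minkowski's inequality over $j$ gives \eqref{eq:tail}.
\end{proof}

\begin{proposition}\label{prop:F}
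There is a constant $\eta_0>0$ such that, for each $Y\geq1$, some $F\in\sA^+$ has the following properties.
\begin{enumerate}
\item[(a)] For all $X\geq 1$ we have $a_F(n,1/X)=X^{-1/2}V(n/X)\sK_{\varphi_Y}(n)$ if $n\geq1$ is admissible, and $a_F(n,1/X)=0$ otherwise.
\item[(b)] $\|F\|\ll Y^C$.
\item[(c)] Let $\mu$ be the restriction of $\mu_{F,F}$ to the nonresidual points. Then $\mu(\Lambda_\pi\geq T)\ll T^{-\eta_0}$ for $T\geq1$, uniformly in $Y$.
\item[(d)] Let $H\in\sA^+$ correspond to a holomorphic cusp form of weight $\kappa>2$ whose $m$-th coefficient is nonzero. Then
\[
\langle F,H\rangle=c_H\int_0^\infty\varphi_Y(x)J_{\kappa-1}(x)\frac{dx}x,
\]
where $c_H\neq0$ does not depend on $Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $s>0$ and $u\in\R$ put
\[
h_j(s,u)=\frac1s\int_0^\infty V(\xi)\,\omega_j\Bigl(\frac{4\pi\sqrt{m\xi}}s\Bigr)e(\xi u)\,d\xi.
\]
Define $f_j$ on $\sG$ by
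\[
f_j\bigl(\mat abcd,t\sqrt{cz+d}\bigr)=t^{-2k}e(ma/c)\,h_j(c,d/c)
\]
if $c>0$, and by $f_j=0$ if $c\leq0$. Let
\[
\mathcal P_j(g)=\sum_{\gamma\in\nn(\Z)\backslash\Gamma}f_j(\gamma g),\qquad F_j=e(-\tfrac k4)\bigl(L+\tfrac12\bigr)\mathcal P_j,\qquad F=\sum_{2^{|j|}\leq Y}F_j .
\]

The function $h_j$ is supported on $s\asymp2^{-j}$ and decays rapidly in $u$. In the coordinates $(a/c,c,d/c)=(x,s,u)$, the left-invariant vector fields have coefficients that are polynomials in $s^{\pm1}$ and $u$. Also $\im gi=s^{-2}(1+u^2)^{-1}$. Hence each derivative of $f_j$ is $O(2^{C|j|}(\im gi)^2)$ and vanishes unless $\im gi\ll4^{|j|}$. Summing over $\gamma$ gives $\|F_j\|\ll2^{C|j|}$, and (b) follows.

If $\gamma=\mat abcd\in\Gamma$ has $c>0$, then
\[
f_j(\gamma\nn(x)\an(y))=\leg cd\ep_d^{2k}\,e\Bigl(\frac{ma}c\Bigr)\,h_j\Bigl(c\sqrt y,\frac{x+d/c}y\Bigr).
\]
Unfolding the sum over $d$, we obtain
\[
a_{\mathcal P_j}(n,y)=\sqrt y\,V(ny)\sum_{4\mid c>0}\frac1c\,\omega_j\Bigl(\frac{4\pi\sqrt{mn}}c\Bigr)\sum_{\substack{d\bmod c\\(d,c)=1}}\leg cd\ep_d^{2k}\,e\Bigl(\frac{m\bar d+nd}c\Bigr).
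\]
Applying $L+\frac12$ removes the coefficients with $n$ not admissible, and in the others it doubles the terms with $4\,\|\,c$. This is the computation in \cite[Lemmas~5.1 and~5.5]{AD} (compare \cite[Proposition~4]{Kohnen85}). It involves only left translations, so it holds on $\sG$. This proves (a).

For (c), apply Theorem~\ref{thm:mean} with both functions equal to $F_j$ and with $\Phi$ the indicator function of \eqref{eq:p0}. Take $1/y$ to be a large fixed power of $2^{|j|+1}$, so that the error is $O(2^{-|j|})$. We have $\E_\pi[\Phi]\gg1$ at the nonresidual points and $\E_\pi[\Phi]\geq0$ at the residual one. By \eqref{eq:crude}, the nonresidual part $\mu_j$ of $\mu_{F_j,F_j}$ therefore has mass $O(2^{-|j|/2})$. Moreover $\int\Lambda_\pi^2\,d\mu_j\ll\|F_j\|^2$. The triangle inequality for spectral projections gives
\[
\mu(\Lambda_\pi\geq T)^{1/2}\ll\sum_{j\in\Z}\min\bigl(2^{-|j|/4},2^{C|j|}T^{-1}\bigr),
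\]
which is bounded by a negative power of $T$.

For (d), let $G$ be the cusp form, so that $H(g,t\sqrt{cz+d})=t^{-2k}(ci+d)^{-\kappa}G(gi)$. Since $LH=H$, it suffices to compute $\langle\mathcal P_j,H\rangle$. In the coordinates above, Haar measure is a multiple of $s\,dx\,ds\,du$, and $gi=x-1/(s^2(u+i))$. We unfold and integrate over $x$, which picks out the $m$-th coefficient of $G$. The result is a nonzero constant times
\[
\int_0^\infty\!\!\int_\R h_j(s,u)\,s^{1-\kappa}\,\overline{W_s(u)}\,du\,ds,\qquad W_s(u)=(u+i)^{-\kappa}e\Bigl(\frac{-m}{s^2(u+i)}\Bigr).
\]
For $\xi>0$, the integral that occurs in the proof of Petersson's formula gives
\[
\int_\R W_s(u)e(-\xi u)\,du=2\pi i^{-\kappa}\Bigl(\frac{\xi s^2}m\Bigr)^{\frac{\kappa-1}2}e^{-2\pi\xi}J_{\kappa-1}\Bigl(\frac{4\pi\sqrt{m\xi}}s\Bigr).
\]
By Plancherel's theorem in $u$, the inner product is a nonzero constant times
\[
\int_0^\infty V(\xi)\xi^{\frac{\kappa-1}2}e^{-2\pi\xi}\,d\xi\cdot\int_0^\infty\omega_j(x)J_{\kappa-1}(x)\frac{dx}x .
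\]
The first factor is positive, and summing over $j$ proves (d).
\end{proof}

\section{An estimate for random Euler products}\label{sec:random}

Put $P_j=\exp(e^j)$ and $x_p=\chi_n(p)$, and let
\[
\mathcal L_j(\pi):=\prod_{p\leq P_j}\bigl(1+b_p(\pi)x_p\bigr).
\]
Under $\Pb$ this is a martingale in $j$ with mean one. It is the density of $\Pb_\pi$ on the coordinates $p\leq P_j$. At a continuous point we write $t$ in place of $\pi$. The goal of this section is the following variant of the Euler product estimate in \cite{Harper1}.

\begin{proposition}\label{prop:chaos}
Let $\nu$ be a positive measure on $\R$ with $\int\log(2+|t|)\,d\nu(t)\ll1$. For $N\geq1$,
\[
\E\biggl[\Bigl(\int\mathcal L_N(t)\,d\nu(t)\Bigr)^{1/2}\biggr]\ll N^{-1/4}.
\]
\end{proposition}

We first prove a ballot theorem. The combination of optional stopping with a correlation inequality follows \cite{DSW}.

\begin{lemma}\label{lem:ballot}
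Let $\xi_1,\dots,\xi_N$ be independent real random variables with $\E\xi_j=0$ and $\E e^{|\xi_j|}\ll1$, and let $S_j=\xi_1+\dots+\xi_j$. Suppose that $a\geq1$ and that $\E S_j^2\gg j$ for $a\leq j\leq N$. Then
\[
\Pb\bigl(S_j\leq a+\log j\ \text{ for all }j\leq N\bigr)\ll a/\sqrt N .
\]
\end{lemma}

\begin{proof}
Let $\tau$ be the first $j$ with $S_j>a+\log j$, with $\tau=\infty$ if there is none. Put $u_j=\Pb(\tau>j)$. Suppose that $a\leq j\leq N$, and let $\sigma=\min(\tau,j)$. Since $\E S_j^4\ll j^2$, H\"older's inequality shows that the negative part of $S_j$ satisfies $\E S_j^-=\frac12\E|S_j|\gg\sqrt j$. Both $S_j^-$ and the indicator function of $\tau>j$ are decreasing functions of the $\xi_i$. Harris's inequality and the identity $\E S_\sigma=0$ therefore give
\[
u_j\sqrt j\ll\E[S_j^-;\tau>j]\leq\E S_\sigma^-=\E S_\sigma^+ .
\]
Now $S_\sigma^+\leq a+3\log\sigma+\sum_i(\xi_i-2\log i)^+$, and the last sum has bounded expectation. Hence
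\begin{equation}\label{eq:bootstrap}
u_j\sqrt j\ll a+\E\log\min(\tau,j).
\end{equation}
This is trivially true for $j<a$ as well. It gives $u_j\ll(a+\log j)/\sqrt j$, and so $\E\log\min(\tau,N)\leq\sum_{j<N}u_j/j\ll a$. A second application of \eqref{eq:bootstrap} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:chaos}]
Define
\[
W_j=\frac1\pi\int_\R\mathcal L_j(s)\frac{ds}{1+s^2},\qquad W=\max_{1\leq j\leq N}W_j .
\]
Doob's inequality gives $\Pb(W>A)\leq1/A$. We claim that, for $A\geq1$ and $t\in\R$,
\begin{equation}\label{eq:claim}
\Pb_t(W\leq A)\ll a/\sqrt N,\qquad a:=\log A+C\log(2+|t|).
\end{equation}
Assume this for the moment, and let $Z=\int\mathcal L_N(t)\,d\nu(t)$. Then $\E[Z;W\leq e^i]\ll(1+i)/\sqrt N$ for $i\geq0$. We split according to the least $i\geq 0$ with $W\leq e^i$. By the Cauchy--Schwarz inequality,
\[
\E Z^{1/2}\ll\sum_{i\geq0}\Bigl(\frac{1+i}{\sqrt N}\Bigr)^{1/2}e^{-i/2}\ll N^{-1/4},
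\]
as required.

It remains to prove \eqref{eq:claim}. Write $v_j=v(t,P_j)$. Since $b_p(t)^2=(2+2\cos(2t\log p))/p+O(p^{-2})$, we have
\[
v_j=2j+2\log|\zeta(1+e^{-j}+2it)|+O(1).
\]
The classical lower bound for $|\zeta|$ to the right of the $1$-line and the trivial upper bound give
\begin{equation}\label{eq:vj}
2j-O(\log(2+|t|))\leq v_j\leq4j+O(1).
\end{equation}
Under $\Pb_t$, the variables $y_p=x_p-(1-\frac1p)b_p(t)$ are independent and bounded, with mean zero and variance $\gg1$. For $s\in I_j=[t,t+e^{-j}]$ we have $b_p(s)-b_p(t)\ll e^{-j}p^{-1/2}\log p$. Expanding the logarithm and using $x_p^2\leq1$ and Mertens' estimates, we find that
\[
\log\mathcal L_j(s)\geq\sum_{p\leq P_j}\Bigl(b_p(s)x_p-\tfrac12b_p(s)^2\Bigr)-O(1)=\sum_{p\leq P_j}b_p(s)y_p+\tfrac12v_j-O(1).
\]
Restrict the integral defining $W_j$ to $I_j$, and apply Jensen's inequality and \eqref{eq:vj}. The term $\frac12v_j$ makes up for the factor $e^{-j}$ coming from the length of $I_j$, and we obtain
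\[
\log W_j\geq S_j+\Delta_j-O(\log(2+|t|)),
\]
where
\[
S_j=\sum_{p\leq P_j}b_p(t)y_p,\qquad\Delta_j=\sum_{p\leq P_j}y_p\cdot e^j\!\int_{I_j}\bigl(b_p(s)-b_p(t)\bigr)ds .
\]
Thus $W\leq A$ implies that $S_j+\Delta_j\leq a$ for every $j\leq N$.

The squares of the coefficients of the $y_p$ have bounded sum in $\Delta_j$, and also in $S_j-S_{j-1}$, where $S_0=0$. By Hoeffding's inequality, the increments $S_j-S_{j-1}$ have bounded exponential moments, and the event $\mathcal B_j=\{\Delta_j<-\log j\}$ has probability $O(j^{-20})$. Let $\mathcal B_0$ be the whole space, and let $i\leq N$ be the last index for which $\mathcal B_i$ occurs. The case $i>N/2$ has probability $O(N^{-19})$. If $i\leq N/2$ and $W\leq A$, then
\begin{equation}\label{eq:barrier}
S_{i+j}-S_i\leq a_i+\log j\qquad(1\leq j\leq N-i),\qquad a_i:=a+|S_i|+2i.
\end{equation}
By \eqref{eq:vj}, the variance of $S_{i+j}-S_i$ is $\gg v_{i+j}-v_i\geq2j-2i-a\geq j$ for $j\geq a_i$. For fixed $i$, both $\mathcal B_i$ and $a_i$ depend only on the primes $p\leq P_i$. Conditionally on those primes, \eqref{eq:barrier} has probability $O(a_i/\sqrt N)$ by Lemma~\ref{lem:ballot}. Since $\E_tS_i^2\ll i$, the Cauchy--Schwarz inequality gives
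\[
\Pb_t(W\leq A)\ll N^{-19}+\frac1{\sqrt N}\sum_{0\leq i\leq N/2}\E_t[a_i;\mathcal B_i]\ll\frac a{\sqrt N}.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:kloo}}\label{sec:proof}

Let $\eta>0$ be a small constant. Put $Y=X^\eta$ and $z=\eta\log X$, so that $\prod_{p\leq z}p\leq X^{2\eta}$. Let $F$ and $\mu$ be as in Proposition~\ref{prop:F}. We choose $\eta$ so small that, for $y=1/X$ and $\ell\leq X^{3\eta}$, the error in Theorem~\ref{thm:mean} is $O(X^{-\delta/2}\|\Phi\|_\infty)$, both when $H=F$ and when $H$ is fixed.

\subsection{Passage to the random model}
Put
\[
N=\lfloor\tfrac1{100}\log\log X\rfloor,\qquad B=e^N,\qquad P=P_N=e^B .
\]
Let $\Phi_0(n)=1$ if $\chi_n(p)=-1$ for some $p\leq z$, and let $\Phi_0(n)=0$ otherwise. At the residual point $\Phi_0$ vanishes $\Pb_\pi$-almost surely, so inserting it removes the theta function.

\begin{lemma}\label{lem:transfer}
Let $\pi_1,\dots,\pi_M$ be nonresidual points with $M\leq B^3$ and $\Lambda_{\pi_i}\leq B$, and put $\mathbf s=(s_i)=(\log\mathcal L_N(\pi_i))$. Let $h:\R^M\to[0,1]$ be $1$-Lipschitz for the sup-norm. Then
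\begin{align}
\sum_n\Phi_0(n)|a_F(n,1/X)|^2\,h(\mathbf s(n))&\leq\int\E_\pi[h(\mathbf s)]\,d\mu(\pi)+O(B^{-1}),\label{eq:transfer1}\\
\frac1X\sum_{X<n\leq2X}h(\mathbf s(n))&\leq\E[h(\mathbf s)]+O(B^{-1}).\label{eq:transfer2}
\end{align}
\end{lemma}

\begin{proof}
Fix a probability density on $\R$ that has finite first moment and is entire of exponential type $1$. Rescale it to width $B^{-4}$ and convolve $h$ with it in each variable. The result $h_1$ takes values in $[0,1]$, and $|h_1-h|\ll MB^{-4}\leq B^{-1}$. By Bernstein's inequality, all partial derivatives of $h_1$ of order $r$ are at most $B^{4r}$ in absolute value. Let $r=2\lceil B^{17}\rceil$, and let $h_2$ be the Taylor polynomial of $h_1$ at the origin of degree $r-1$. Then
\[
|h_1(\mathbf s)-h_2(\mathbf s)|\leq R(\mathbf s):=\frac{(B^4M)^r}{r!}\sum_{i=1}^Ms_i^r .
\]
For a suitable $C$, the polynomial $\Psi=h_2+R+C/B$ therefore satisfies
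\begin{equation}\label{eq:majorant}
0\leq h\leq\Psi\leq h+2R+2C/B .
\end{equation}

Each $s_i$ is a sum over $p\leq P$ of bounded functions of $n\bmod p$. Hence $\Psi(\mathbf s(n))$ is a sum of $P^{O(r)}$ terms of size $P^{O(r)}$, each depending on $n$ modulo at most $r$ primes $p\leq P$. Since $P^r=\exp(O(B^{18}))=X^{o(1)}$, we may apply Theorem~\ref{thm:mean} to each term multiplied by $\Phi_0$. This shows that the left-hand side of \eqref{eq:transfer1} is at most
\[
\int\E_\pi[\Phi_0\Psi(\mathbf s)]\,d\mu_{F,F}(\pi)+O(X^{-\delta/3})\leq\int\E_\pi[\Psi(\mathbf s)]\,d\mu(\pi)+O(X^{-\delta/3}).
\]

By \eqref{eq:majorant} it remains to bound the contribution of $R$. The $p$-th summand of $s_i$ is $O(|b_p(\pi_i)|)$, and its mean under $\Pb_\pi$ is $O(b_p(\pi_i)^2+|b_p(\pi_i)b_p(\pi)|)$. Lemma~\ref{lem:v} and the Cauchy--Schwarz inequality give $\E_\pi s_i\ll B\sqrt{\log\Lambda_\pi}$. Hoeffding's inequality then gives
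\[
\E_\pi s_i^r\leq(CB)^r\bigl(r^{r/2}+(\log\Lambda_\pi)^{r/2}\bigr).
\]
By Proposition~\ref{prop:F}(c) we have $\int(\log\Lambda_\pi)^{r/2}\,d\mu\leq(Cr)^{r/2}$. Therefore
\[
\int\E_\pi[R(\mathbf s)]\,d\mu(\pi)\leq M\Bigl(\frac{CB^8}{\sqrt r}\Bigr)^r\ll B^{-1}.
\]
This proves \eqref{eq:transfer1}. The proof of \eqref{eq:transfer2} is the same, with $\Pb$ in place of $\Pb_\pi$ and with the count of integers in a residue class in place of Theorem~\ref{thm:mean}.
\end{proof}

\subsection{The upper bound}
Let $Z^*=\int\mathcal L_N(\pi)\,d\mu(\pi)$. We first replace this integral by a finite sum. Discard the points with $\Lambda_\pi>N^{1/\eta_0}$, whose total mass is $O(1/N)$. Keep the remaining cuspidal points, of which there are $N^{O(1)}$. Divide the remaining range of $t$ into intervals of length $B^{-2}$, and move the mass of each interval to one of its points. This produces
\[
Z=\sum_{i=1}^M\mu_i\,\mathcal L_N(\pi_i)=\sum_{i=1}^M\mu_ie^{s_i},\qquad M\leq B^3,\qquad\sum_i\mu_i\ll1 .
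\]
Bounding total variation by the Hellinger distance between product measures, we have
\[
\E|\mathcal L_N(t)-\mathcal L_N(t')|\ll\Bigl(\sum_{p\leq P}\bigl(b_p(t)-b_p(t')\bigr)^2\Bigr)^{1/2}\ll|t-t'|\,B .
\]
Hence $\E|Z-Z^*|\ll1/N$. If $\pi_i$ is cuspidal, then Lemma~\ref{lem:v} gives
\[
\E\,\mathcal L_N(\pi_i)^{1/2}\leq\prod_{p\leq P}\Bigl(1-\frac{b_p(\pi_i)^2}{12}\Bigr)\leq e^{-N/24}.
\]
Proposition~\ref{prop:chaos} applies to the continuous points, in view of Proposition~\ref{prop:F}(c). Altogether,
\begin{equation}\label{eq:Z}
\E Z^{1/2}\ll N^{O(1)}e^{-N/24}+N^{-1/4}\ll N^{-1/4}.
\end{equation}

Now put $w=(N^{-1}+\min(Z,N))^{1/2}$. As a function of $\mathbf s$, its logarithm is $\frac12$-Lipschitz for the sup-norm. So Lemma~\ref{lem:transfer} applies both to $w/\sqrt{2N}$ and to $1/(w\sqrt N)$. By \eqref{eq:transfer2} and \eqref{eq:Z},
\begin{equation}\label{eq:w1}
\frac1X\sum_{X<n\leq2X}w(n)\ll\E Z^{1/2}+N^{-1/2}\ll N^{-1/4}.
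\end{equation}
Next, we have $Z^*/w\leq Z^{1/2}+N^{-1/2}Z+N^{1/2}|Z-Z^*|$. By \eqref{eq:transfer1} and Proposition~\ref{prop:F}(a),
\begin{equation}\label{eq:w2}
\frac1X\sum_{\substack{n\in\sN\\X<n\leq2X}}\Phi_0(n)\frac{|\sK_{\varphi_Y}(n)|^2}{w(n)}\leq\E\Bigl[\frac{Z^*}w\Bigr]+O\Bigl(\frac{\sqrt N}B\Bigr)\ll N^{-1/4}.
\end{equation}
The Cauchy--Schwarz inequality, \eqref{eq:w1}, and \eqref{eq:w2} give
\[
\frac1X\sum_{\substack{n\in\sN\\X<n\leq2X}}\Phi_0(n)\,|\sK_{\varphi_Y}(n)|\ll N^{-1/4}.
\]
By \eqref{eq:tail} we may replace $\varphi_Y$ by $\varphi$. The number of $n\leq2X$ with $\Phi_0(n)=0$ is
\[
\ll X\prod_{p\leq z}\frac{p+1}{2p}\ll_A\frac X{(\log X)^A}
\]
for every $A$. By \eqref{eq:tail} and the Cauchy--Schwarz inequality, these $n$ contribute a negligible amount. Since $N\asymp\log\log X$, summing over dyadic ranges proves (i).

\subsection{The lower bounds}
Choose a large $\kappa$ for which $\int_0^\infty\varphi(x)J_{\kappa-1}(x)\frac{dx}x\neq0$. In Petersson's formula for the plus space \cite[Proposition~4]{Kohnen85}, with both indices equal to $m$, the diagonal term dominates as $\kappa\to\infty$. So there is a Hecke eigenform of weight $\kappa$ in the plus space whose $m$-th coefficient is nonzero. Let $H\in\sA^+$ and $\pi$ correspond to it. The measure $\mu_{F,H}$ is concentrated at $\pi$, and Proposition~\ref{prop:F}(d) gives $|\langle F,H\rangle|\gg1$ for large $X$.

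Let $\Phi$ be the indicator function of those $n$ that satisfy \eqref{eq:p0} together with
\[
\chi_n(p)=\operatorname{sgn}\lambda_\pi(p)\qquad(p\leq z,\ p\neq p_0),
\]
where we take $\operatorname{sgn}0=1$. Put $\alpha=\E[\Phi]$ and $\beta=\E_\pi[\Phi]$. Then $\alpha=X^{-o(1)}$, and
\begin{equation}\label{eq:ratio}
\frac\beta\alpha\gg\prod_{p\leq z}\bigl(1+|b_p(\pi)|\bigr)\geq\exp\Bigl(\frac{c\sqrt z}{\log z}\Bigr)
\end{equation}
for some $c>0$. Here we used Deligne's bound $|\lambda_\pi(p)|\leq2$ and the prime number theorem $\sum_{p\leq z}\lambda_\pi(p)^2\sim z/\log z$ for the Rankin--Selberg $L$-function. With $y=1/X$, Theorem~\ref{thm:mean} gives
\[
\Bigl|\sum_n\Phi(n)a_F(n,y)\overline{a_H(n,y)}\Bigr|\gg\beta,\qquad\sum_n\Phi(n)|a_H(n,y)|^2\ll\beta .
\]
Hence $\sum_n\Phi(n)|a_F(n,y)|^2\gg\beta$ by the Cauchy--Schwarz inequality. Only $n\in\sN$ contribute, and the truncation error in \eqref{eq:tail} is $o(\beta)$. Therefore
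\[
\frac1X\sum_{n\in\sN,\ n\leq3X}\Phi(n)|\sK_\varphi(n)|^2\gg\beta .
\]
This sum has $O(\alpha X)$ nonzero terms, so one of them is $\gg\beta/\alpha$. After replacing $X$ by $X/3$, the bound for the maximum follows from \eqref{eq:ratio}. If instead $\Phi$ is the indicator function of \eqref{eq:p0} alone, then $\beta\gg1$, and the same argument gives the bound for the mean square. This proves (ii). \qed

\begin{thebibliography}{99}

\bibitem{AD} N.~Andersen and W.~Duke, \emph{Modular invariants for real quadratic fields and Kloosterman sums}, Algebra Number Theory \textbf{14} (2020). References are to the corrected arXiv version.

\bibitem{BM} E.~M. Baruch and Z.~Mao, \emph{A generalized Kohnen--Zagier formula for Maass forms}, J. Lond. Math. Soc. (2) \textbf{82} (2010).

\bibitem{DSW} D.~Denisov, A.~Sakhanenko, and V.~Wachtel, \emph{First-passage times for random walks with nonidentically distributed increments}, Ann. Probab. \textbf{46} (2018).

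\bibitem{DFI} W.~Duke, J.~B. Friedlander, and H.~Iwaniec, \emph{Weyl sums for quadratic roots}, Int. Math. Res. Not. IMRN (2012).

\bibitem{DIT-cycle} W.~Duke, \"O.~Imamo\=glu, and \'A.~T\'oth, \emph{Cycle integrals of the $j$-function and mock modular forms}, Ann. of Math. (2) \textbf{173} (2011).

\bibitem{DIT-geom} W.~Duke, \"O.~Imamo\=glu, and \'A.~T\'oth, \emph{Geometric invariants for real quadratic fields}, Ann. of Math. (2) \textbf{184} (2016).

\bibitem{GKS} S.~Gun, W.~Kohnen, and K.~Soundararajan, \emph{Large Fourier coefficients of half-integer weight modular forms}, Amer. J. Math. \textbf{146} (2024).

\bibitem{Harper1} A.~J. Harper, \emph{Moments of random multiplicative functions, I: Low moments, better than squareroot cancellation, and critical multiplicative chaos}, Forum Math. Pi \textbf{8} (2020).

\bibitem{Harper2} A.~J. Harper, \emph{The typical size of character and zeta sums is $o(\sqrt x)$}, preprint (2023).

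\bibitem{HL1} J.~Hoffstein and P.~Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, Ann. of Math. (2) \textbf{140} (1994).

\bibitem{HL2} J.~Hoffstein and P.~Lockhart, \emph{Omega results for automorphic $L$-functions}, Proc. Sympos. Pure Math. \textbf{66}, Part 2, Amer. Math. Soc., 1999.

\bibitem{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem{Jutila} M.~Jutila, \emph{On mean values of $L$-functions and short character sums with real characters}, Acta Arith. \textbf{26} (1975).

\bibitem{KS} S.~Katok and P.~Sarnak, \emph{Heegner points, cycles and Maass forms}, Israel J. Math. \textbf{84} (1993).

\bibitem{KimSarnak} H.~H. Kim, \emph{Functoriality for the exterior square of $\mathrm{GL}_4$ and the symmetric fourth of $\mathrm{GL}_2$}, with Appendix~2 by H.~H. Kim and P.~Sarnak, J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem{Kohnen80} W.~Kohnen, \emph{Modular forms of half-integral weight on $\Gamma_0(4)$}, Math. Ann. \textbf{248} (1980).

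\bibitem{Kohnen85} W.~Kohnen, \emph{Fourier coefficients of modular forms of half-integral weight}, Math. Ann. \textbf{271} (1985).

\bibitem{LRS} W.~Luo, Z.~Rudnick, and P.~Sarnak, \emph{The variance of arithmetic measures associated to closed geodesics on the modular surface}, J. Mod. Dyn. \textbf{3} (2009).

\bibitem{Masri} R.~Masri, \emph{The asymptotic distribution of traces of cycle integrals of the $j$-function}, Duke Math. J. \textbf{161} (2012).

\bibitem{RS} M.~Radziwi\l\l{} and K.~Soundararajan, \emph{Moments and distribution of central $L$-values of quadratic twists of elliptic curves}, Invent. Math. \textbf{202} (2015).

\bibitem{Sarnak} P.~Sarnak, \emph{Asymptotic behavior of periodic orbits of the horocycle flow and Eisenstein series}, Comm. Pure Appl. Math. \textbf{34} (1981).

\bibitem{Selberg} A.~Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math. \textbf{8}, Amer. Math. Soc., 1965.

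\bibitem{Shimura} G.~Shimura, \emph{On modular forms of half integral weight}, Ann. of Math. (2) \textbf{97} (1973).

\bibitem{Watson} G.~N. Watson, \emph{A treatise on the theory of Bessel functions}, 2nd ed., Cambridge Univ. Press, 1944.

\bibitem{Young} M.~P. Young, \emph{Weyl-type hybrid subconvexity bounds for twisted $L$-functions and Heegner points on shrinking sets}, J. Eur. Math. Soc. \textbf{19} (2017).

\end{thebibliography}

\end{document}
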